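\documentclass[10pt,a4paper,leqno]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\T}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}

\title{Persistent wave resistance, and the infinite train of solitons\\ generated by a ship in dead water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the large-time behavior of the forced Korteweg-de Vries equation, which models the internal waves of a ship sailing near the critical speed. Since 1982, computations and experiments have indicated that such a disturbance emits solitons upstream without end. We prove that this is the case, for forcing of arbitrary size, throughout an explicit band of speeds. The solution issued from rest stays uniformly bounded near and ahead of the ship, and its front splits into infinitely many solitons, whose amplitudes are bounded from below. In the same band, the mean wave resistance is positive for all initial data, and for this property the upper end of the band is optimal. It follows that a ship driven by a small constant force cannot stay well inside the band.
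\end{abstract}

\section{Introduction}
A ship sailing on light water that overlies heavier water may be slowed down dramatically when its speed approaches that of long internal waves. Ekman~\cite{Ekman} traced this dead-water phenomenon to the waves raised at the interface; see~\cite{MVD,Fourdrinoy} for modern experiments. Duch\^ene~\cite{Duchene} derived several nonlinear models for it from the two-layer Euler equations, the simplest being the forced Korteweg-de Vries (fKdV) equation. He proved that the waves remain small, on the time scale of the model, when the speed is not critical. Near the critical speed, where the phenomenon takes place, his conclusions are numerical. If the lower layer is the thicker one, solitary waves leave the ship one after another and run ahead of it, and the wave resistance oscillates about a positive mean.

The same equation is the standard model for transcritical flow past an obstacle, and this behavior is its best known feature. It was discovered numerically by Wu and Wu~\cite{WuWu}, analyzed in~\cite{Akylas,Cole,GS,Wu}, and compared with experiments in~\cite{MH,LYW}. The accepted explanation, due to Grimshaw and Smyth~\cite{GS}, matches a steady hydraulic flow with modulated wave trains, and is formal. Other works concern the Cauchy problem~\cite{BZ}, steady solutions and their stability~\cite{Miles,CW,CLSW,KB}, or linear models~\cite{RBRP}. To our knowledge, it has not been proved that the emission goes on forever, that the mean drag is positive, or even that the waves remain bounded. The obstacle is that the forcing destroys integrability, is neither small nor decaying in time, and drives the $L^2$ norm to infinity.

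\medskip

In this paper we answer these three questions. To each hull we attach a number $c_*$, given by a variational formula, which is positive in the configuration described above. Denoting by $c$ the speed of the ship relative to the critical speed, we prove the following.
\begin{enumerate}
\item If $|c|<c_*$, the mean wave resistance is positive for all initial data. This holds for variable speeds as well. If $c>c_*$, there is a steady flow without drag.
\item For every $c$, the waves generated from rest are bounded near and ahead of the ship, uniformly in time.
\item If $|c|<c_*$, the front of these waves resolves into an infinite train of solitons. They are ordered by size, they all outrun the ship, and their amplitudes tend to a positive limit.
\end{enumerate}

The closest earlier results concern the unforced equation. Decaying data produce finitely many solitons~\cite{ES}, whereas step-like data produce infinitely many, as Khruslov~\cite{Khruslov} proved; see~\cite{EGKT,GGJM} for later developments. In those works the scattering data are known at all times. Here they are not, and all the solitons are created by the forcing.

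We borrow several ideas. Virial identities for the mass were used by Mu\~noz and Ponce~\cite{MP}, and our way of optimizing the weight is that of the test function method~\cite{MiP}. We also use Kato's smoothing effect~\cite{Kato}, the perturbation formula for the reflection coefficient~\cite{KN}, the trace formula of Deift and Trubowitz~\cite{DT}, almost analytic cutoffs~\cite{HS}, and Dubrovin's equation~\cite{Dubrovin}. The monotonicity which separates the solitons is analogous to the sorting property of the Toda lattice~\cite{Moser}.

\paragraph{Outline of the paper.} The model and the results are stated in Section~\ref{sec:model}. Section~\ref{sec:drag} deals with the wave resistance. In Section~\ref{sec:lax} we show what remains of the Lax pair in the presence of the ship. The uniform bound is proved in Section~\ref{sec:bound}, and the train of solitons is obtained in Section~\ref{sec:train}. Section~\ref{sec:conclusion} discusses the scope of the results. Steady solutions are constructed in Appendix~\ref{app:steady}, and Appendix~\ref{app:schr} contains the proofs of two lemmas on Schr\"odinger operators.

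\paragraph{Notations.} The norm of $L^p(\RR)$ is $|\cdot|_p$, and integrals without bounds are over $\RR$. A dot denotes a time derivative. The letter $C$ stands for a positive constant which may change from line to line and never depends on time. It is called absolute if it depends on none of the data. We write $\dd A$ for the area measure on $\mathbb C$, and $Q_p(x)\equiv2p^2\sech^2(px)$ for the soliton.

\section{The model and the main results}\label{sec:model}

\subsection{The basic equation}
In the frame of the ship, the resonant part $\eta_+$ of the interface deformation satisfies~\cite[Section 4]{Duchene}
\[\partial_t\eta_++(1-\mathrm{Fr})\partial_x\eta_++\mathsf a\,\eta_+\partial_x\eta_++\mathsf d\,\partial_x^3\eta_+=-\mathsf e\,\zeta_1'(x).\]
Here $\zeta_1\le0$ is the hull, $\mathrm{Fr}$ the Froude number, and $\mathsf d,\mathsf e>0$. The coefficient $\mathsf a$ has the sign of $\delta^2-\gamma$, where $\delta$ and $\gamma$ are the ratios of the depths and of the densities (upper over lower). We assume $\mathsf a\ne0$, set $u=\mathsf a\eta_+/(6\mathsf d)$, and multiply time by $\mathsf d$. This yields
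\begin{equation}\label{fKdV}
u_t-cu_x+6uu_x+u_{xxx}=-f'(x),
\end{equation}
with $c=(\mathrm{Fr}-1)/\mathsf d$ and $f=\mathsf a\mathsf e\zeta_1/(6\mathsf d^2)$. Thus $f\ge0$ when $\delta^2<\gamma$, which is the case of a thick lower layer. Throughout the paper, $f\in C_c^\infty(\RR)$ is real and supported in $[-b,b]$, with $b\ge1$. The ship sails to the right. Up to a positive factor, the wave resistance of~\cite{Duchene} is
\begin{equation}\label{CW}
C_W(t)\equiv-\int uf'=\frac12\frac{\dd}{\dd t}|u|_2^2 .
\end{equation}

Equation~\eqref{fKdV} is globally well-posed in $H^s$ for $s\ge3$~\cite{BZ}. The weighted energy estimates of~\cite{Kato} are unaffected by a source in $C_c^\infty$. Hence the solution with $u(0)=0$ is a smooth function of time with values in the Schwartz class, and all its derivatives decay faster than any exponential as $x\to+\infty$, locally uniformly in time.

\subsection{The transcritical band}
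\begin{Definition}
Let $\mathcal P$ be the set of nonnegative $\varphi\in C_c^\infty(\RR)$ such that $\int\varphi=1$ and $I(\varphi)\equiv\int_{\{\varphi>0\}}(\varphi'')^2/\varphi<\infty$. We define $c_*\ge0$ by
\begin{equation}\label{cstar}
c_*^2\equiv\sup_{\varphi\in\mathcal P}\Big(12\int f\varphi-I(\varphi)\Big).
\end{equation}
\end{Definition}
The set $\mathcal P$ contains the normalized fourth powers of test functions. For $\varphi_L=L^{-1}\varphi(\cdot/L)$, one has $I(\varphi_L)=L^{-4}I(\varphi)$ and $L\int f\varphi_L\to\varphi(0)\int f$ as $L\to\infty$. So the supremum lies in $[0,12\max f]$, and
\[\int f>0\quad\Longrightarrow\quad c_*>0.\]
In particular $c_*>0$ for every hull if $\delta^2<\gamma$.

\subsection{Description of the results}
In our first result the speed may depend on time. We set $\bar c^{\,2}\equiv\limsup_{t\to\infty}\frac1t\int_0^tc^2$, with $\bar c\ge0$.

\begin{Theorem}[Persistent drag]\label{th:drag}
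Let $c$ be continuous with $\bar c<\infty$, and let $u\in C([0,\infty);H^3)$ solve~\eqref{fKdV}. Then $|u(t)|_2^2\le C(1+t)$. If $\bar c<c_*$, then
\[\liminf_{t\to\infty}\frac1t\int_0^tC_W>0\qquad\text{and}\qquad\limsup_{t\to\infty}\frac1t\int_0^tC_W\ge k_*\frac{(c_*^2-\bar c^{\,2})^3}{c_*^3},\]
where $k_*>0$ is an absolute constant.
\end{Theorem}

The threshold $c_*$ cannot be increased.
\begin{Proposition}\label{prop:steady}
For each constant $c>c_*$, equation~\eqref{fKdV} has a smooth, exponentially decaying steady solution. For this solution $C_W=0$.
\end{Proposition}

In the next two theorems, $c$ is constant and $u(0)=0$.

\begin{Theorem}[Uniform bound]\label{th:bound}
For all $c\in\RR$ and $a\in\RR$, the solution is bounded on $\{x\ge a,\ t\ge0\}$. The eigenvalues of $\partial_x^2+u(\cdot,t)$ are bounded from above, uniformly in time.
\end{Theorem}

\begin{Theorem}[Infinite train of solitons]\label{th:train}
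Assume $|c|<c_*$, and set $V_*\equiv(c_*-c)/2>0$. There exist an infinite sequence
\[p_1\ge p_2\ge p_3\ge\cdots,\qquad 4p_n^2\ge\frac{c_*+c}2>0,\]
and $C^1$ functions $x_n(t)$, each defined for large $t$, such that as $t\to\infty$
\[x_n(t)-x_{n+1}(t)\to+\infty,\qquad\dot x_n(t)\to4p_n^2-c\ge V_*,\]
and, for every $K\ge1$,
\begin{equation}\label{resolution}
u(\cdot,t)-\sum_{n=1}^KQ_{p_n}\big(\cdot-x_n(t)\big)\longrightarrow0\quad\text{in }(L^1\cap L^\infty)\Big(\frac{x_K(t)+x_{K+1}(t)}2,\infty\Big).
\end{equation}
Moreover, for $0<V<V_*$,
\begin{equation}\label{bore}
\liminf_{t\to\infty}\frac1t\int_{Vt}^\infty u(x,t)\,\dd x\ge\frac{c_*+c}6(V_*-V).
\end{equation}
Finally, there is $\lambda_0>0$ such that, for large $t$, the number of eigenvalues of $\partial_x^2+u(\cdot,t)$ above $\lambda_0$ lies between $t/C$ and $Ct$.
\end{Theorem}

\begin{Remark}
The eigenvalues correspond to the solitons that would emerge if the forcing were switched off at time $t$. So solitons are produced at a linear rate. For a broad hull $f(x/L)$, one has $c_*^2\to12\max f$ as $L\to\infty$, and we recover the band predicted in~\cite{GS}. The right-hand side of~\eqref{bore} is exactly the mass beyond $x=Vt$ of the hydraulic bore, which has height $(c_*+c)/6$ and speed $V_*$.
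\end{Remark}

One may also prescribe the towing force rather than the speed, as in a numerical experiment of~\cite[Section 3.2]{Duchene}. Equation~\eqref{fKdV} is then coupled with
\begin{equation}\label{Newton}
\mathsf m\,\dot c=F-C_W,\qquad\mathsf m>0,\quad F>0.
\end{equation}
\begin{Corollary}\label{cor:force}
Every solution of~\eqref{fKdV},~\eqref{Newton} with $u\in C([0,\infty);H^3)$ satisfies $\bar c^{\,2}\ge c_*^2-c_*(F/k_*)^{1/3}$.
\end{Corollary}

\section{The wave resistance}\label{sec:drag}
The results of this section rest on a lower bound for the flux of mass past the ship, which holds for every state of the fluid. For $\varphi\in\mathcal P$, this flux is
\[\mathcal F_\varphi\equiv\int\varphi\,(u_{xx}+3u^2-cu+f)=\int\big(3\varphi u^2+(\varphi''-c\varphi)u+f\varphi\big).\]
One has $\varphi''=0$ almost everywhere on $\{\varphi=0\}$, and $\int(\varphi''-c\varphi)^2/\varphi=I(\varphi)+c^2$ because $\int\varphi''=0$. Completing the square gives
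\begin{align}
\mathcal F_\varphi&\ge\frac1{12}\Big(12\int f\varphi-I(\varphi)-c^2\Big),\label{flux1}\\
\mathcal F_\varphi&\ge2\int\varphi u^2-\frac{I(\varphi)+c^2}4-|f|_\infty.\label{flux2}
\end{align}

\begin{proof}[Proof of Theorem~\ref{th:drag}]
Fix $\varphi^0\in\mathcal P$ once and for all. Given $\varphi\in\mathcal P$, let $\Psi\in C_c^\infty$ be the primitive of $\varphi-\varphi^0_L$. Then $\frac{\dd}{\dd t}\int\Psi u=\mathcal F_\varphi-\mathcal F_{\varphi^0_L}$. For large $L$, with an absolute constant,
\[|\Psi|_2\le C\sqrt L,\qquad\mathcal F_{\varphi^0_L}\le C\Big(\frac{|u|_2^2+|f|_1}L+\frac{|c|+L^{-2}}{\sqrt L}|u|_2\Big).\]
Set $Y(t)=\sup_{s\le t}|u(s)|_2^2$ and $c_t=(\frac1t\int_0^tc^2)^{1/2}$. We take $L=\Gamma t$ with $\Gamma>0$, and integrate over $[0,t]$. For large $t$,
\begin{equation}\label{balance}
\int_0^t\mathcal F_\varphi\le C\Big(\sqrt{\Gamma t}\,\big(|u(t)|_2+|u(0)|_2\big)+\frac{Y+|f|_1}\Gamma+\big(c_t+(\Gamma t)^{-2}\big)\sqrt{\frac{tY}\Gamma}\,\Big).
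\end{equation}

\emph{Step 1: Upper bound.} Take $\Gamma=1$ and $\varphi>0$ on $[-b,b]$. By~\eqref{flux2} and~\eqref{balance}, $\int_0^t\int_{-b}^bu^2\le C(t+Y)$ for large $t$. Then~\eqref{CW} and the Cauchy-Schwarz inequality give $Y\le C+C\sqrt{t(t+Y)}$. Hence $Y\le C(1+t)$.

\emph{Step 2: Lower bounds.} Let $E_-$ and $E_+$ be the lower and upper limits of $|u(t)|_2^2/t$. They are twice those of $\frac1t\int_0^tC_W$. We divide~\eqref{balance} by $t$, let $t\to\infty$ along a sequence realizing $E_-$, and use~\eqref{flux1}. Taking the supremum over $\varphi$, we find
\[c_*^2-\bar c^{\,2}\le C\Big(\sqrt{\Gamma E_-}+\frac{E_+}\Gamma+\bar c\sqrt{\frac{E_+}\Gamma}\,\Big)\qquad\text{for all }\Gamma>0,\]
with an absolute constant. As $E_+<\infty$, a large $\Gamma$ shows that $E_->0$. The choice $\Gamma=E_+^{1/3}$ gives $c_*^2-\bar c^{\,2}\le C(E_+^{2/3}+c_*E_+^{1/3})$. This proves the second bound if $E_+\le c_*^3$. That bound is obvious otherwise.
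\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:force}]
We may assume $\bar c<c_*$. Theorem~\ref{th:drag} and~\eqref{Newton} give $|\dot c|\le C\sqrt{1+t}$. Since $\int_0^tc^2=O(t)$, this forces $c(t)=o(t)$. By~\eqref{Newton}, $\frac1t\int_0^tC_W\to F$, and Theorem~\ref{th:drag} concludes.
\end{proof}

\section{The Lax pair in the presence of the ship}\label{sec:lax}
From now on $c$ is constant and $u(0)=0$. The idea is that radiation travels backwards relative to the ship, so that little of it should be found near and ahead of the hull. We express this as a bound on the reflection coefficient which does not involve the size of $u$.

\subsection{Scattering data}
Let $A(t)\equiv\partial_x^2+u(\cdot,t)$. Its spectrum consists of $(-\infty,0]$ and of finitely many eigenvalues $\lambda_j=\kappa_j^2$, $\kappa_j>0$, with normalized real eigenfunctions $\psi_j$. We write
\[\lambda=\kappa^2,\qquad\kappa=\eta+ik.\]
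Let $\psi(x,t;\kappa)$ be the Jost solution of $A\psi=\lambda\psi$ which behaves like $e^{-\kappa x+(4\kappa^3-c\kappa)t}$ as $x\to+\infty$. It is an entire function of $\kappa$, because of the fast decay of $u$ on the right. For $\eta>0$ and $\kappa\neq\kappa_j$, we define the reflection coefficient $r(\kappa,t)$ by requiring that
\[\psi_-\equiv\psi(-\kappa)+r\,\psi(\kappa)\]
be square integrable at $-\infty$. The kernel of $(\lambda-A)^{-1}$ is $\psi_-(x)\psi(y)/(2\kappa)$ for $x\le y$. Its value $g$ on the diagonal satisfies
\begin{equation}\label{green}
2\kappa g=\psi(\kappa)\psi(-\kappa)+r\psi(\kappa)^2.
\end{equation}
At fixed $(x,t)$, the function $r\psi^2$ is meromorphic in $\{\eta>0\}$, with simple poles at the $\kappa_j$ and residues $\psi_j^2$. It extends continuously to the imaginary axis minus the origin, near which $\kappa r$ is bounded. Moreover, $r\psi^2$ and its $x$-derivatives decay faster than any power of $k$, uniformly in every strip $0\le\eta\le\eta_1$. These facts are recalled in Appendix~\ref{app:schr}, where the next two lemmas are proved.

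\begin{Lemma}\label{lem:local}
Let $|u|\le S$ on $[x,\infty)$, let $\sigma=\sqrt S+|\kappa|$, and let $A\phi=\lambda\phi$. With absolute constants:
\begin{enumerate}
\item[(i)] $|\phi(x)|^2+\sigma^{-2}|\phi_x(x)|^2\le C\sigma\int_x^{x+1/\sigma}|\phi|^2$;
\item[(ii)] if $|\eta|\le\sqrt S$, then $|\phi(x)|^2\le C\sqrt S\int_x^\infty|\phi|^2$;
\item[(iii)] $|g(x;\kappa)|\le C\sigma/|\Im\lambda|$, and $\sum_{\lambda_j\le S}\psi_j(x)^2\le C\sqrt S$.
\end{enumerate}
\end{Lemma}

Let $h(\phi)$ be one of $\lambda^n\phi^2$, $\lambda^n\phi\phi_x$, $\lambda^n\phi_x^2$, with $n\ge0$. We set
\[\T[h]\equiv4\sum_j\kappa_jh(\psi_j)+\frac2{i\pi}\int_{i\RR}\kappa r\,h(\psi)\,\dd\kappa .\]
\begin{Lemma}[Trace formulas]\label{lem:trace}
One has
\[\T[\phi^2]=u,\qquad\T[\phi\phi_x]=\frac{u_x}2,\qquad\T[\phi_x^2]=\frac{u_{xx}+u^2}4,\qquad\T[\lambda\phi^2]=\frac{u_{xx}+3u^2}4.\]
\end{Lemma}
We shall move the integral off the axis by Stokes' formula. If $\Theta$ is smooth and the integrands decay fast enough,
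\begin{equation}\label{stokes}
\frac2{i\pi}\int_{i\RR}\Theta\,\kappa r\,h(\psi)\,\dd\kappa=-4\sum_j\Theta(\kappa_j)\kappa_jh(\psi_j)-\frac4\pi\int_{\eta>0}\bar\partial\Theta\,\kappa r\,h(\psi)\,\dd A .
\end{equation}

\subsection{Evolution in time}
Set $B\phi\equiv(c-4\lambda-2u)\phi_x+u_x\phi$. If $A\phi=\lambda\phi$, a direct computation and~\eqref{fKdV} give
\begin{equation}\label{lax0}
(A-\lambda)B\phi=(u_{xxx}+6uu_x-cu_x)\phi=-(u_t+f')\phi.
\end{equation}
If this holds at all times with a fixed $\lambda$, then $(A-\lambda)(\phi_t-B\phi)=f'\phi$.

We apply this to $\psi$. The defect $\chi\equiv\psi_t-B\psi$ decays faster than any exponential at $+\infty$, so it vanishes for $x\ge b$. For $\eta>0$ and $k\neq0$, it follows that
\begin{equation}\label{chi}
\chi=-(\lambda-A)^{-1}(f'\psi)+\Big(\int f'g\Big)\psi,
\end{equation}
since both sides solve the same equation and vanish for $x\ge b$. Next, $\partial_t\psi_--B\psi_-$ is square integrable at $-\infty$ and equals $\dot r\psi$ for $x\ge b$. So it equals $-(\lambda-A)^{-1}(f'\psi_-)$, and
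\begin{equation}\label{rdot}
\dot r=-\frac1{2\kappa}\int f'\psi_-^2,\qquad r|_{t=0}=0.
\end{equation}

For nonreal $\lambda$ we define
\[N\equiv-\frac{\Im(\bar\psi\psi_x)}{\Im\lambda}.\]
Then $N_x=-|\psi|^2$, and $N=\int_x^\infty|\psi|^2$ if $\eta>0$. In that case, the rank-one operator $\one_{x<b}(\lambda-A)^{-1}\one_{x>b}$ has norm at most $1/|\Im\lambda|$. This means that
\begin{equation}\label{rankone}
N(b)\int_{-\infty}^b|\psi_-|^2\le\frac{4|\kappa|^2}{|\Im\lambda|^2},\qquad\text{whence}\qquad|\dot r|\,N(b)\le\frac{2|f'|_\infty|\kappa|}{|\Im\lambda|^2}.
\end{equation}

\subsection{A monotonicity formula}
From $\psi_t=B\psi+\chi$ and $A\psi=\lambda\psi$, one checks that $\partial_t|\psi|^2+J_x=2\Re(\bar\psi\chi)$, where
\begin{equation}\label{J}
J\equiv(8\Re\lambda-2u-c)|\psi|^2-4|\psi_x|^2=(6\Re\lambda-c)|\psi|^2-6|\psi_x|^2+(|\psi|^2)_{xx}.
\end{equation}
Thus $N_t-J$ is independent of $x$ on $[b,\infty)$. It vanishes identically for the free Jost solution, so it tends to $0$ at $+\infty$. Hence $N_t=J$ for $x\ge b$, whatever the sign of $\eta$.

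The point is that $u$ does not appear in the second expression of $J$. Let $s_\ell$ be the multiple of $\sin^6(x/\ell)\one_{[0,\pi\ell]}$ with integral one, and write $\langle v\rangle_a\equiv\int s_\ell(x-a)v(x)\,\dd x$.

\begin{Lemma}\label{lem:mono}
For every $a\in\RR$,
\begin{equation}\label{kato}
\langle J\rangle_a\le-\langle|\psi_x|^2\rangle_a-(c-6\Re\lambda-9\ell^{-2})\langle|\psi|^2\rangle_a .
\end{equation}
If $\Im\lambda\ne0$, $a(t)=b+Vt$ with $V\ge0$, and $\omega\equiv c+V-6\Re\lambda-9\ell^{-2}\ge0$, then
\begin{equation}\label{mono}
\frac{\dd}{\dd t}\langle N\rangle_{a(t)}\le-2\sqrt\omega\,|\Im\lambda|\,\langle|N|\rangle_{a(t)}.
\end{equation}
\end{Lemma}
\begin{proof}
Write $s_\ell(x-a)=z(x)^2$, where $z$ is a multiple of $\sin^3((x-a)/\ell)$ on $[a,a+\pi\ell]$. One has $\int z^2|\psi_x|^2=\int|(z\psi)_x|^2+\int zz''|\psi|^2$, and therefore
\[\int z^2\big((|\psi|^2)_{xx}-5|\psi_x|^2\big)\le\int(2z'^2-3zz'')|\psi|^2=\frac9{\ell^2}\int z^2|\psi|^2.\]
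This is~\eqref{kato}. The left-hand side of~\eqref{mono} equals $\langle J-V|\psi|^2\rangle_a\le-\langle|\psi_x|^2+\omega|\psi|^2\rangle_a$. We conclude since $|\Im\lambda||N|\le|\psi||\psi_x|$.
\end{proof}

Let $\eta>0$. Since $N$ decreases in $x$, we have $N(a+\pi\ell)\le\langle N\rangle_a\le N(a)$. Combining~\eqref{rdot},~\eqref{rankone} and~\eqref{mono}, we obtain, if $\omega\ge0$,
\begin{equation}\label{duhamel}
|r(\kappa,t)|\,N(b+Vt+\pi\ell,t;\kappa)\le\frac{2|f'|_\infty|\kappa|}{|\Im\lambda|^2}\int_0^te^{-2\sqrt\omega|\Im\lambda|(t-s)}\,\dd s.
\end{equation}

\section{The uniform bound}\label{sec:bound}
Theorem~\ref{th:bound} is proved by a continuity argument. We first show that a bound $A\le\Lambda$, with $\Lambda$ large, implies $u\ge-\Lambda/4$ near and ahead of the hull. This lower bound makes the largest solitons cross the hull too quickly to be amplified further, which improves the bound on $A$.

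\subsection{From small reflection to pointwise bounds}
\begin{Lemma}\label{lem:point}
There is an absolute constant $C_1\ge1$ with the following property. Fix $t$ and $a$, and let $1\le k_0\le\sqrt\Lambda$. Assume that $A\le\Lambda$ and that
\begin{equation}\label{hyp}
|r|\,N(a)\le k_0^2\,\eta^{-3}|k|^{-3}\qquad\text{for }0<\eta\le1,\ |k|\ge k_0.
\end{equation}
Then $|u|\le C_1\Lambda$ and $u\ge-C_1k_0\sqrt\Lambda$ on $[a,\infty)$.
\end{Lemma}
\begin{proof}
Let $S=\max(\Lambda,\sup_{[a,\infty)}|u|)$ and $x\ge a$. Fix $\theta\in C_c^\infty(\mathbb C)$ such that $\theta(z)=1$ for $|z|\le2$, $0\le\theta\le1$ on $\RR$, and $|\bar\partial\theta(z)|\le C|\Im z|^3$. Set $\Theta(\kappa)=\theta(\kappa^2/k_0^2)$. Then $\bar\partial\Theta$ is supported in $\{|\kappa|\le Ck_0\}$, and $|\bar\partial\Theta|\le Ck_0^{-1}(|\Im\lambda|/k_0^2)^3$. We split the integral in $u=\T[\phi^2]$ with the weights $\Theta$ and $1-\Theta$.

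In the first part we may replace $r\psi^2$ by $2\kappa g$, because of~\eqref{green} and since $\Theta\,\kappa\psi(\kappa)\psi(-\kappa)$ is odd. Formula~\eqref{stokes} holds for $2\kappa g$, which has the same poles and residues. By Lemma~\ref{lem:local}(iii), the area integral is $O(k_0\sqrt S)$.

In the second part we apply~\eqref{stokes} with the cutoff $(1-\Theta)\beta(\eta)$, where $\beta=1$ near $0$ and $\beta=0$ on $[1,\infty)$. This cutoff is supported in $\{\eta\le1,\ |k|\ge k_0\}$, where there is no pole, and its $\bar\partial$-derivative is $O(\eta^3)$. By Lemma~\ref{lem:local}(ii) and~\eqref{hyp}, one has $|\kappa r\psi^2|\le C\sqrt S\,k_0^2\eta^{-3}k^{-2}$ there. So this part is also $O(k_0\sqrt S)$. Altogether,
\[u(x)=4\sum_j\big(1-\Theta(\kappa_j)\big)\kappa_j\psi_j(x)^2+O(k_0\sqrt S).\]
The sum is nonnegative, and is at most $C\sqrt{\Lambda S}$ by Lemma~\ref{lem:local}(iii). Hence $S\le C\sqrt{\Lambda S}$, that is $S\le C\Lambda$. Both bounds follow.
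\end{proof}

\subsection{Crossing the hull}
\begin{Proposition}\label{prop:cross}
There is $\Lambda_0=\Lambda_0(f,c,b)$ such that, if $\Lambda\ge\Lambda_0$ and $A(t)\le\Lambda$ for $t\in[0,T]$, then $-\Lambda/4\le u\le C_1\Lambda$ on $[-b,\infty)\times[0,T]$.
\end{Proposition}
\begin{proof}
Set $k_0=\sqrt\Lambda/(4C_1)$ and $a_1=b+\pi$. We use Lemma~\ref{lem:mono} with $\ell=1$ and $V=0$. The constants below are independent of $\Lambda$, $T$ and $\kappa$, and $\Lambda$ is taken large compared with them. By conjugation it suffices to consider $k\ge k_0$.

\medskip

\emph{Step 1: Ahead of the hull.} For $0<\eta\le1$ one has $\omega\ge k^2$ and $\Im\lambda=2\eta k$. So~\eqref{duhamel} gives
\begin{equation}\label{up}
|r|\,N(a_1)\le C\eta^{-3}k^{-3}.
\end{equation}
By Lemma~\ref{lem:point}, $|u|\le C_1\Lambda$ on $[a_1,\infty)$. It remains to prove that
\begin{equation}\label{goal}
N(-b)\le CN(a_1)\qquad\text{for }0<\eta\le1,\ k\ge k_0.
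\end{equation}
Indeed, Lemma~\ref{lem:point} then applies with $a=-b$, and gives the proposition.

\medskip

\emph{Step 2: The Weyl function at $a_1$.} We claim that $\Im(\bar\psi\psi_x)(a_1)<0$ in the domain $\{|\kappa|>K_0,\ 0<\arg\kappa<2\pi/3\}$, for some $K_0=K_0(c)$. For $\eta>0$ this holds because $N>0$. For $\eta=0$ the quantity equals $-k$. For $\eta<0$ one has $\Im\lambda<0$ and $\omega\ge0$. Since $N=|\psi|^2/(2\eta)<0$ at $t=0$, inequality~\eqref{mono} gives $N(a_1)\le\langle N\rangle_b<0$ at all times. This proves the claim.

Thus $m\equiv(\psi_x/\psi)(a_1)$ maps this domain holomorphically into the lower half-plane, and
\begin{equation}\label{mN}
|\Im m|\,|\psi(a_1)|^2=|\Im\lambda|\,N(a_1)\qquad(\eta>0).
\end{equation}
At $\kappa=ke^{i\pi/4}$, Step 1 and Lemma~\ref{lem:local}(i) give $|\psi(a_1)|^2\le CkN(a_1)$ and $|\psi_x(a_1)|^2\le Ck^3N(a_1)$. With~\eqref{mN}, these yield
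\begin{equation}\label{m}
|\Im m|\ge k/C,\qquad|m|\le Ck.
\end{equation}
For $0<\eta\le1$, the points $ke^{i\pi/4}$ and $\eta+ik$ are at bounded hyperbolic distance in the domain. By the Schwarz-Pick lemma,~\eqref{m} also holds at $\eta+ik$. In particular $|\psi(a_1)|^2$ is comparable to $\eta N(a_1)$ there.

\medskip

\emph{Step 3: Proof of~\eqref{goal} for $\eta=1$.} Set $Z=N(a_1)$. By Step 2 and the first expression in~\eqref{J}, $\dot Z=J(a_1)\ge-C_2k^2Z$ for some constant $C_2$. Let $\nu=C_2+1$, and define
\[\Phi_0(x)=\int_{-\infty}^xe^{\nu y}\one_{[-a_1-1,\,a_1]}(y)\,\dd y,\qquad\Phi=s_1*\Phi_0,\qquad Y=\int\Phi|\psi|^2 .\]
Then $\Phi\le\nu^{-1}\Phi'+C\one_{x>a_1}$, and $\Phi\ge1/C$ on $[-b,\infty)$. In particular $N(-b)\le CY$. As $\Phi'$ is a positive superposition of translates of $s_1$, inequality~\eqref{kato} gives
\[\int\Phi'J\le-k^2\int\Phi'|\psi|^2\le-\nu k^2Y+Ck^2Z.\]
We now estimate the two terms of~\eqref{chi}, recalling that $\Im\lambda=2k$. The first has $L^2$ norm at most $C\sqrt Y/k$. For the second, the Cauchy-Schwarz inequality and~\eqref{rankone} give
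\[\Big|\int f'g\Big|\le\frac{|f'|_\infty}{2|\kappa|}\Big(N(-b)\int_{-\infty}^b|\psi_-|^2\Big)^{1/2}\le\frac Ck\sqrt{\frac YZ}.\]
Since $\dot Y=\int\Phi'J+2\Re\int\Phi\bar\psi\chi$, the ratio $\varrho=Y/Z$ satisfies
\[\dot\varrho\le-k^2\varrho+Ck^2+\frac Ck\big(\varrho+\varrho^{3/2}\big).\]
At $t=0$ one has $|\psi|^2=e^{-2x}$, so $\varrho(0)\le C$. As $k$ is large, $\varrho\le C$ on $[0,T]$. This is~\eqref{goal} for $\eta=1$.

\medskip

\emph{Step 4: Proof of~\eqref{goal} for $0<\eta<1$.} Let $\phi=\psi(\cdot\,;1+ik)/\psi(a_1;1+ik)$ and $\lambda_1=(1+ik)^2$. Steps 2 and 3 give $\int_{-b}^{a_1}|\phi|^2\le C$. Since $N$ decreases in $x$, the Wronskian $W$ of $\phi$ and $\bar\phi$ satisfies $|W(x)|\ge|W(a_1)|\ge k/C$ for $x\le a_1$. For $\psi=\psi(\cdot\,;\eta+ik)$, write
\[(\psi,\psi_x)=\alpha(x)(\phi,\phi_x)+\beta(x)(\bar\phi,\bar\phi_x).\]
Then $\alpha'\phi+\beta'\bar\phi=0$ and $\alpha'\phi_x+\beta'\bar\phi_x=(\lambda-\lambda_1)\alpha\phi+(\lambda-\bar\lambda_1)\beta\bar\phi$. As $|\lambda-\lambda_1|+|\lambda-\bar\lambda_1|\le Ck$, we get
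\[|\alpha'|+|\beta'|\le C|\phi|^2(|\alpha|+|\beta|)\qquad\text{on }[-b,a_1].\]
By~\eqref{m}, $|\alpha|+|\beta|\le C|\psi(a_1)|$ at $x=a_1$. Gronwall's lemma extends this bound to $[-b,a_1]$. Hence $\int_{-b}^{a_1}|\psi|^2\le C|\psi(a_1)|^2\le CN(a_1)$, which is~\eqref{goal}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:bound}}
Let $\mu(a,t)$ be the top of the spectrum of $A(t)$ on $(-\infty,a)$, with a Dirichlet condition at $a$. It is continuous, vanishes at $t=0$, and tends to the top of the spectrum of $A(t)$ as $a\to\infty$. Where $\mu>0$, it is a simple eigenvalue and a $C^1$ function of $(a,t)$. If $\phi$ is the normalized eigenfunction, then $\mu_a=\phi_x(a)^2>0$ and $\mu_t=\int_{-\infty}^au_t\phi^2$. We multiply~\eqref{lax0} by $\phi$ and integrate by parts. This gives Dubrovin's equation with a source,
\begin{equation}\label{dubrovin}
\mu_t+\big(4\mu+2u(a,t)-c\big)\mu_a=-\int_{-\infty}^af'\phi^2 .
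\end{equation}

Let $\Lambda$ be large, and assume that $A(t)\le\Lambda$ on $[0,T]$. We claim that
\[\mu(a,t)<\bar\mu(a)\equiv\frac\Lambda4\Big(3-\frac1{\sqrt{a+b+1}}\Big)\qquad\text{for }a\ge-b,\ t\in[0,T].\]
If not, there are $a_2>-b$ and a first time $t>0$ at which $\mu(a,t)=\bar\mu(a)$ for some $a\in[-b,a_2]$. At this point $\mu_t\ge0$ and $\mu\ge\Lambda/2$. By Proposition~\ref{prop:cross}, $4\mu+2u-c\ge\Lambda$.

If $a=-b$, the source in~\eqref{dubrovin} vanishes, so $\mu_t<0$, a contradiction. If $a>-b$, then $\mu_a\ge\bar\mu'(a)$, and~\eqref{dubrovin} gives
\begin{equation}\label{touch}
\frac{\Lambda^2}8(a+b+1)^{-3/2}\le|f'|_\infty\int_{-b}^{\min(a,b)}\phi^2 .
\end{equation}
For $a\le4b$ this is false, since $\Lambda$ is large. For $a>4b$, let $z$ equal $1$ on $(-\infty,b]$, vanish on $[a/2,\infty)$, and be affine in between. Then
\[\big(\mu(a,t)-\mu(a/2,t)\big)|z\phi|_2^2\le\int z\phi\,(\mu(a,t)-A)(z\phi)=\int z'^2\phi^2\le16a^{-2}.\]
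Also $\mu(a,t)-\mu(a/2,t)\ge\bar\mu(a)-\bar\mu(a/2)\ge a^{-1/2}/C$. So the integral in~\eqref{touch} is at most $Ca^{-3/2}$, and~\eqref{touch} is false again.

The claim implies $A(t)\le3\Lambda/4$ on $[0,T]$. The top of the spectrum being continuous in time, we conclude that $A(t)\le\Lambda$ for all $t\ge0$. Proposition~\ref{prop:cross} then bounds $u$ on $[-b,\infty)$. As $b$ may be taken arbitrarily large, the theorem is proved.\qed

\section{The train of solitons}\label{sec:train}
In this section $|c|<c_*$, so that $V_*>\max(0,-c)$. We use the mass located ahead of $x$,
\[w(x,t)\equiv\int_x^\infty u(y,t)\,\dd y,\qquad w_t=u_{xx}+3u^2-cu+f.\]
We show first that an unbounded mass escapes upstream, and then that it gathers into solitons.

\subsection{The upstream mass}
Let us prove~\eqref{bore}. For $\varphi\in\mathcal P$ and a path $\xi(t)$, the computation leading to~\eqref{flux1} gives
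\begin{equation}\label{moving}
\frac{\dd}{\dd t}\int\varphi(x-\xi)\,w\,\dd x\ge\int\varphi(x-\xi)f\,\dd x-\frac{I(\varphi)+(c+\dot\xi)^2}{12}.
\end{equation}
Let $\tau=V/c_*\in(0,1)$ and $\varepsilon>0$. On $[0,(1-\tau)t]$ we use~\eqref{moving} with $\xi=0$ and a function $\varphi$ realizing~\eqref{cstar} up to $\varepsilon$. On $[(1-\tau)t,t]$ we move $\xi$ from $0$ to $Vt$ at speed $c_*$, and use another function with $I(\varphi)\le\varepsilon$. During this second stage the term involving $f$ contributes $O(1)$.

By Theorem~\ref{th:bound}, $w$ is uniformly Lipschitz in $x$ on every right half-line. So changing $\varphi$, or replacing it by a point evaluation, costs $O(1)$. Therefore
\[12\,w(Vt,t)\ge t\big[(1-\tau)(c_*^2-c^2)-\tau(c+c_*)^2-\varepsilon\big]-O(1).\]
The bracket equals $2(c_*+c)(V_*-V)-\varepsilon$, and~\eqref{bore} follows.

\subsection{Differential inequalities ahead of the ship}
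We fix $V$ with $\max(0,-c)<V<V_*$, and set $\Delta[u]\equiv uu_{xx}+u^3-u_x^2$.

\begin{Proposition}\label{prop:front}
There exist $\lambda_0>0$, $t_0>0$, and a smooth function $\theta:\RR\to[0,1]$ vanishing on $(-\infty,\lambda_0]$, such that in the region $\{x\ge Vt,\ t\ge t_0\}$, for each $h$,
\begin{equation}\label{sum}
\T[h]=4\sum_j\theta(\lambda_j)\kappa_jh(\psi_j)+O(x^{-3}).
\end{equation}
In this region all the derivatives of $u$ are bounded, and
\begin{equation}\label{ineq}
u\ge-Cx^{-3},\qquad\Delta[u]\ge-Cx^{-3},\qquad u_{xx}+3u^2\ge4\lambda_0u-Cx^{-3}.
\end{equation}
\end{Proposition}
\begin{proof}
Choose $V'$ with $\max(0,-c)<V'<V$. Set $\lambda_0=(c+V')/24$ and $\ell^2=18/(c+V')$. If $\eta>0$, $k\neq0$ and $\Re\lambda\le2\lambda_0$, then~\eqref{duhamel} applies with the speed $V'$. It gives $|r|N(b+V't+\pi\ell)\le Ct|\kappa|\,|\Im\lambda|^{-2}$.

Let $S\ge1$ bound $|u|$ on $[b,\infty)$ at all times, and let $\sigma=\sqrt S+|\kappa|$. For $y\ge b$, Lemma~\ref{lem:local}(i) gives
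\[|\Im\lambda|N(y)\le|\psi\psi_x|(y)\le C\sigma^2\big(N(y)-N(y+1/\sigma)\big).\]
So $N$ decays in space at the exponential rate $|\Im\lambda|/(C\sigma)$. In the region under consideration, with $t_0$ large, one has $t\le Cx$ and $x-(b+V't+\pi\ell)\ge x/C$. Using Lemma~\ref{lem:local}(i) again, we obtain
\begin{equation}\label{small}
|r\,h(\psi)|\le C\,x\,\sigma^{C}\,|\Im\lambda|^{-2}\exp\Big(-\frac{x|\Im\lambda|}{C\sigma}\Big).
\end{equation}

Let $\theta=0$ on $(-\infty,\lambda_0]$ and $\theta=1$ on $[2\lambda_0,\infty)$. Extend it by $\tilde\theta(\lambda)=\sum_{n=0}^5\theta^{(n)}(\Re\lambda)(i\Im\lambda)^n/n!$. Then $\bar\partial\tilde\theta$ is $O(|\Im\lambda|^5)$, and is supported in $\{\lambda_0\le\Re\lambda\le2\lambda_0\}$. We apply~\eqref{stokes} with $\Theta=(1-\tilde\theta(\kappa^2))e^{\varepsilon\kappa^2}$, $\varepsilon>0$. This is legitimate, because the integrand decays rapidly at infinity. For $\eta\le1$ this follows from the decay of $r$ in strips, and for $\eta\ge1$ from~\eqref{small} and the factor $e^{\varepsilon\kappa^2}$. Letting $\varepsilon\to0$, we get~\eqref{sum} with a remainder bounded by
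\[Cx\int|s|^3(1+|s|)^C\exp\Big(-\frac{x|s|}{C\sqrt{1+|s|}}\Big)\dd s\le Cx^{-3}.\]

We now use Lemma~\ref{lem:trace}. The weights in~\eqref{sum} are nonnegative, and the $\lambda_j$ are bounded by Theorem~\ref{th:bound}. Since $\T[\phi^2]=u$ is bounded, so is $\T[\lambda\phi^2]$, and hence so is $\T[\phi_x^2]=\T[\lambda\phi^2]-u^2/2$. It follows that each $\T[h]$ is bounded. Now $\partial_x^n(\phi^2)$ is a combination of forms $h$, with coefficients that are polynomials in $u,\dots,\partial_x^{n-2}u$. By induction, all the space derivatives of $u$ are bounded. The equation then bounds the time derivatives.

The first and third inequalities in~\eqref{ineq} follow directly from~\eqref{sum}. The second is the Cauchy-Schwarz inequality, because $\Delta[u]=4\big(\T[\phi^2]\T[\phi_x^2]-\T[\phi\phi_x]^2\big)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:train}}
We work in the region $x\ge Vt$, with $t$ large. By~\eqref{bore}, $w(Vt,t)\to\infty$. By~\eqref{ineq}, $w$ is nonnegative and nonincreasing in $x$, up to a uniform error $o(1)$.

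\medskip

\emph{Step 1: A Lyapunov functional.} Let $\zeta$ be smooth, nonincreasing, and equal to zero near $+\infty$. Set
\[P_\zeta(t)\equiv\int_{Vt}^\infty\zeta(w)\,u^2\,\dd x.\]
For large $t$ the integrand vanishes near $x=Vt$. As $u$ is bounded,~\eqref{ineq} gives
\[P_\zeta\le C\int_{Vt}^\infty\zeta(w)u\,\dd x+o(1)=C\int_0^\infty\zeta+o(1),\]
so $P_\zeta$ is bounded. Ahead of the hull, one has
\[w_t=u_{xx}+3u^2-cu,\qquad(u^2)_t=-\partial_x\big(4u^3+2uu_{xx}-u_x^2-cu^2\big).\]
An integration by parts, using $w_x=-u$, yields
\begin{equation}\label{lyap}
\dot P_\zeta=\int_{Vt}^\infty|\zeta'(w)|\,u\,\Delta[u]\,\dd x.
\end{equation}
By~\eqref{ineq}, $u\Delta[u]\ge-Cx^{-3}$, and $x^{-3}$ is integrable over the region $\{x\ge Vt,\ t\ge t_0\}$. Hence $P_\zeta(t)$ has a limit as $t\to\infty$, and
\begin{equation}\label{finite}
\int^\infty\!\!\int_{Vt}^\infty|\zeta'(w)|\,\big|u\Delta[u]\big|\,\dd x\,\dd t<\infty.
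\end{equation}

\emph{Step 2: Local limits are solitons.} Let $t_j\to\infty$ and $y_j\ge Vt_j$ be such that $w(y_j,t_j)$ is bounded. Then $y_j-Vt_j\to\infty$, since $u$ is bounded. Along a subsequence, $u(y_j+x,t_j+t)$ converges in $C^\infty_{\rm loc}(\RR^2)$ to some $q\ge0$. The translates of $w$ are locally bounded. Applying~\eqref{finite} with $\zeta'<0$ on arbitrarily large intervals, we find $q\Delta[q]=0$.

Where $q>0$, this reads $(\log q)_{xx}+q=0$. The solutions of this equation are the functions $Q_p(x-x_0)$, which never vanish. So $q(\cdot,0)$ is either zero or a translate of some $Q_p$. One has $Q_p''+3Q_p^2=4p^2Q_p$. Hence, by~\eqref{ineq} and Theorem~\ref{th:bound}, $\lambda_0\le p^2\le C$.

\medskip

\emph{Step 3: The crests.} Call \emph{crest} a point where $u_x=0$ and $u\ge\lambda_0$. Given $M>0$, let $y(t)>Vt$ be the rightmost point where $w=M$. By Step 2, the following holds on $[y(t),\infty)$ as $t\to\infty$.
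\begin{itemize}
\item Near each crest, $u$ is $o(1)$-close in $C^\infty_{\rm loc}$ to a soliton centered at that crest. In particular the crest is a nondegenerate maximum, of height at least $2\lambda_0-o(1)$.
\item The mutual distances of the crests tend to infinity.
\item Each point where $u\ge\lambda_0$ is within distance $C$ of a crest or of $y(t)$, with $C$ independent of $M$.
\end{itemize}
Where $u\le\lambda_0$, the inequalities~\eqref{ineq} give $u_{xx}\ge\lambda_0u-Cx^{-3}$. The maximum principle then yields
\begin{equation}\label{tails}
|u(x,t)|\le C\sum_ze^{-\sqrt{\lambda_0}|x-z|}+Cx^{-3}\qquad\text{for }x\ge y(t).
\end{equation}
Here $z$ runs over $y(t)$ and the crests to its right, and $C$ is independent of $M$. Integrating~\eqref{tails}, we see that there are at least $M/C-2$ such crests.

Since $M$ is arbitrary, the $n$-th crest from the right, denoted $x_n(t)$, exists for every $n$ and all large $t$. Moreover $w(x_n(t),t)$ is bounded. The crests are nondegenerate and their heights stay away from $\lambda_0$, so none appears or disappears to the right of $x_n$ at large times. By the implicit function theorem, $x_n$ is $C^1$. Set $p_n(t)=(u(x_n(t),t)/2)^{1/2}$. The local convergence and~\eqref{tails} give~\eqref{resolution}, with $p_n(t)$ in place of $p_n$.

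\medskip

\emph{Step 4: Convergence of the amplitudes.} Consider a sequence of times tending to infinity along which every $p_n(t)$ has a limit $p_n\ge\sqrt{\lambda_0}$. Set $M_0=0$ and $M_n=4(p_1+\dots+p_n)$, and define
\[U(M)\equiv\tfrac12(M-M_{n-1})(M_n-M)\qquad\text{for }M_{n-1}\le M\le M_n.\]
Near the $n$-th crest, $w$ converges to $M_{n-1}+2p_n\big(1-\tanh(p_n(x-x_n))\big)$, and so $u$ converges to $U(w)$. By Step 3, $P_\zeta\to\int_0^\infty\zeta U$ along our sequence. But by Step 1, the limit of $P_\zeta$ does not depend on the sequence, whatever $\zeta$. This determines the function $U$, hence its zeros $M_n$, hence all the $p_n$. Therefore $p_n(t)\to p_n$ as $t\to\infty$, and~\eqref{resolution} is proved.

\medskip

\emph{Step 5: Speeds and counting.} At $x_n(t)$ one has $\dot x_n=-u_{xt}/u_{xx}$. By~\eqref{fKdV} and Step 3, this tends to $4p_n^2-c$. Since $x_n>x_{n+1}$, it follows that $p_n\ge p_{n+1}$. As $w(x_n(t),t)$ is bounded,~\eqref{bore} shows that for each $V''<V_*$ one has $x_n(t)\ge V''t$ at large times. So $4p_n^2-c\ge V_*$, that is $4p_n^2\ge(c_*+c)/2$.

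Finally, we integrate~\eqref{sum} with $h=\phi^2$ over $[Vt,\infty)$. This gives $w(Vt,t)\le C\,\#\{j:\lambda_j>\lambda_0\}+o(1)$, and the lower bound on the number of eigenvalues follows from~\eqref{bore}. The upper bound follows from Theorem~\ref{th:drag} and the Lieb-Thirring inequality $\sum_j\kappa_j^3\le\frac3{16}|u|_2^2$~\cite{LT}.\qed

\section{Overview of results and discussion}\label{sec:conclusion}
We have shown that, within the fKdV model, a ship with $|c|<c_*$ never stops making waves. Its mean drag is positive, the waves near and ahead of it stay bounded, and it is preceded by infinitely many solitons. This establishes the perpetual emission reported in~\cite{WuWu,Wu}, and the positive mean resistance computed in~\cite{Duchene} for a thick lower layer. Under a small constant force, Corollary~\ref{cor:force} shows that the ship cannot remain well inside the band.

Let us also say what is not proved. We obtain a linear rate of emission, but not its exact periodicity. Formula~\eqref{resolution} describes any fixed number of leading waves, and not the whole bore behind them. The threshold $c_*$ is optimal in Theorem~\ref{th:drag}, where the data are arbitrary. We do not claim that the emission from rest stops exactly at $c=\pm c_*$. Corollary~\ref{cor:force} does not decide between oscillations of the speed and a lasting subcritical or supercritical motion.

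Finally, our theorems concern the model. They carry over to the two-layer Euler equations only on time intervals where the KdV approximation has been justified, and under the assumptions of that justification; see~\cite{Duchene}. A result for the Euler equations that is uniform in time remains open.

\appendix

\section{Proof of Proposition~\ref{prop:steady}}\label{app:steady}
We look for $U\in H^2$ such that $U''+3U^2-cU+f=0$. Call a solution \emph{stable} if the spectrum of $\partial_x^2+6U-c$ lies in $(-\infty,0)$. A stable solution exists for large $c$, by the contraction principle. By the implicit function theorem, the set of $c>0$ which admit a stable solution is open. Let $(c_\sharp,\infty)$ be its unbounded component. It suffices to prove that $c_\sharp\le c_*$, and we may assume $c_\sharp>0$.

Let $U_n$ be stable solutions with speeds $c_n\downarrow c_\sharp$. For them $\mathcal F_\varphi=0$. Applying~\eqref{flux2} to the translates of a fixed $\varphi$, we bound $U_n$ in $L^2$ on all unit intervals. By the equation, $U_n$ is then bounded in $W^{3,\infty}(\RR)$.

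On $(b,\infty)$, the function $U_n$ is either zero, or a translate of $-\frac{c_n}2\sinh^{-2}(\sqrt{c_n}x/2)$ with its pole to the left of $b$, or a translate of $Q_{\sqrt{c_n}/2}$. In the last case the center cannot tend to $+\infty$, because $\partial_x^2+6Q_{\sqrt c/2}-c$ has the positive eigenvalue $5c/4$. The same holds on $(-\infty,-b)$. So the $U_n$ decay exponentially, uniformly in $n$, and a subsequence converges in $H^2$ to a solution $U$ with speed $c_\sharp$.

This solution is not stable, by the definition of $c_\sharp$. The top of the spectrum of $\partial_x^2+6U-c_\sharp$ is therefore $0$, and is an isolated eigenvalue. Let $\varphi>0$ be the eigenfunction with $\int\varphi=1$. Integrating $\varphi''=(c_\sharp-6U)\varphi$ gives $\int U\varphi=c_\sharp/6$. Testing the equation of $U$ with $\varphi$ gives $\int f\varphi=3\int U^2\varphi$. Hence
\[12\int f\varphi-I(\varphi)=36\int U^2\varphi-\int(c_\sharp-6U)^2\varphi=c_\sharp^2 .\]
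As $|\varphi'|+|\varphi''|\le C\varphi$, we can approximate $\varphi$ by the normalized functions $\varphi\,\beta(\cdot/L)^4\in\mathcal P$, where $\beta\in C_c^\infty$ equals $1$ near $0$. This gives $c_*\ge c_\sharp$.\qed

\section{Facts on Schr\"odinger operators}\label{app:schr}
Time is fixed in this appendix. Let $\phi_-$ be the Jost solution behaving like $e^{\kappa x}$ at $-\infty$. Its Volterra equation gives
\[r\,e^{2(4\kappa^3-c\kappa)t}=\frac{\int e^{\kappa y}u\phi_-\,\dd y}{2\kappa-\int e^{-\kappa y}u\phi_-\,\dd y}.\]
The denominator is $2\kappa$ divided by the transmission coefficient, and the latter is bounded near $0$ and near infinity in $\{\eta\ge0\}$~\cite{DT}. The derivatives of $e^{-\kappa y}\phi_-$ with respect to $y$ are bounded, uniformly for $\eta\ge0$ and $|\kappa|\ge1$. Integrations by parts then show that the numerator decays rapidly in vertical strips. Together with~\eqref{green}, this gives the properties of $r$ listed in Section~\ref{sec:lax}.

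\begin{proof}[Proof of Lemma~\ref{lem:local}]
After rescaling $[x,x+1/\sigma]$ to $[0,1]$, one has $|\phi''|\le|\phi|$. Then (i) follows from the embedding $H^2(0,1)\subset C^1([0,1])$.

For (ii), we rescale so that $S=1$ and $x=0$. Bounded values of $\kappa$ are covered by (i). For large $\kappa$, variation of constants gives $\phi(y)=\alpha e^{\kappa y}+\beta e^{-\kappa y}+O\big((|\alpha|+|\beta|)/|\kappa|\big)$ on $[0,1]$. The two exponentials have norms comparable to $1$ in $L^2(0,1)$, and their inner product is $O(1/|\kappa|)$. This proves (ii).

Let $G$ be the kernel of $(\lambda-A)^{-1}$. By the resolvent identity and (i),
\[|\Im g(x)|=|\Im\lambda|\int|G(x,y)|^2\,\dd y\ge\frac{|\Im\lambda|\,|g(x)|^2}{C\sigma}.\]
This is the first part of (iii). The second follows by taking $\lambda=iS$, since then $|\Im g|\ge\sum_jS\psi_j^2/(S^2+\lambda_j^2)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trace}]
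The first identity is the formula of~\cite{DT}; we recall its proof. As $|\kappa|\to\infty$ in $\{\eta\ge0\}$, one has $\kappa^2g=\frac\kappa2+\frac u{4\kappa}+O(|\kappa|^{-2})$. Integrating $\kappa^2g$ around a large half-disk gives
\[\frac{i\pi u}4-\lim_{\rho\to\infty}\int_{-i\rho}^{i\rho}\kappa^2g\,\dd\kappa=i\pi\sum_j\kappa_j\psi_j^2.\]
By~\eqref{green} and parity, $\kappa^2g$ may be replaced by $\kappa r\psi^2/2$ in the integral. This gives $u=\T[\phi^2]$. Differentiating, we get the second identity.

If $A\phi=\lambda\phi$, then $(\partial_x^3+4u\partial_x+2u_x)\phi^2=4\lambda\partial_x\phi^2$. Hence $4\partial_x\T[\lambda\phi^2]=\partial_x(u_{xx}+3u^2)$. Both $\T[\lambda\phi^2]$ and $u_{xx}+3u^2$ vanish at $+\infty$, the former by the Riemann-Lebesgue lemma. This gives the fourth identity. The third follows from $\phi_x^2=\frac12(\phi^2)_{xx}-(\lambda-u)\phi^2$.
\end{proof}

\end{document}
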